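\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{rmk}[defn]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\std}{\mathrm{std}}
\DeclareMathOperator{\sm}{sm}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Hypersurfaces of section for a dense set of Hamiltonian flows]{Global hypersurfaces of section for a dense set of Hamiltonian flows in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A global hypersurface of section reduces a Hamiltonian flow on an energy level to a symplectic diffeomorphism. Its boundary has to be an invariant submanifold of codimension two, and beyond two degrees of freedom such submanifolds have been found only for special flows.

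This paper shows that every closed regular energy level, in a symplectic manifold of any dimension at least four, is a $C^{1,\alpha}$-limit of smooth levels with a global hypersurface of section, for every $\alpha<1$. No contact or rationality condition is needed. We prove more: after a change of time, the approximating flows map equivariantly to the Hopf flow on a sphere. This stronger statement fails in the $C^2$-topology. We further show that every Hamiltonian on a closed symplectic manifold has $C^1$-small perturbations for which all energies, outside a set of arbitrarily small measure, carry such sections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A global surface of section for a flow on a closed 3-manifold is a compact surface which is bounded by periodic orbits and is crossed transversely, again and again, by all other orbits. Since the work of Poincar\'e and Birkhoff \cite{Bir}, such surfaces have been a basic tool for Hamiltonian systems with two degrees of freedom, because they replace the flow on an energy level by an area-preserving map. Much is known about their existence. Strictly convex energy levels in $\R^4$ have them \cite{HWZ}. If the boundary may cover its orbits several times, they exist for transitive Anosov flows \cite{Fri}, for generic Reeb flows \cite{CM,CDHR} and for a dense set of stable Hamiltonian structures \cite{CR}. A recent preprint \cite{Reeb} obtains them for all Reeb flows in dimension three.

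With three or more degrees of freedom, the boundary of a section has to be a closed invariant submanifold of codimension two. It is no longer a union of periodic orbits, so neither closing lemmas nor holomorphic curves supply it. Two kinds of result are available. By a theorem of Giroux and Mohsen \cite{Gir}, every closed contact manifold has \emph{some} contact form whose Reeb flow admits a global hypersurface of section. Moreno and van Koert \cite{MvK} construct sections for a \emph{given} flow, the spatial restricted three-body problem, where a symmetry provides the boundary. They point out that the required invariant sets are hard to find in general. This leaves a basic problem: can an arbitrary Hamiltonian flow on a closed energy level be approximated by Hamiltonian flows which have a global hypersurface of section?

This paper gives a positive answer in all dimensions. Let $Y$ be any closed cooriented hypersurface in a symplectic manifold of dimension at least four, and let $0<\alpha<1$. We prove that $Y$ is a $C^{1,\alpha}$-limit of smooth hypersurfaces whose characteristic flows have an embedded global hypersurface of section, with a return map that is smooth up to the boundary (Theorem \ref{thm:main}). In particular, the vector fields converge in $C^{\alpha}$. The sections are obtained from a \emph{Hopf map}, by which we mean a smooth map to a sphere that takes the suitably parametrised flow to the Hopf flow. For Hopf maps the regularity is optimal: in every dimension, density fails in $C^2$ (Proposition \ref{prop:sharp}). We also treat many energies at once. Any Hamiltonian on a closed symplectic manifold has a $C^1$-small perturbation whose levels have sections for all energies outside a set of arbitrarily small measure (Theorem \ref{thm:energies}).

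The idea is to produce a divisor with normal crossings whose angular coordinates increase along the flow. We obtain it from Donaldson's approximately holomorphic sections \cite{Don}, which were adapted to odd dimensions in \cite{IMP,MT}. In \cite{Gir}, the phase of one such section turns quickly along the Reeb flow, because the contact form is the connection form. Without a contact form we use two connections on one line bundle, so that it is the \emph{relative} phase of two sections which turns quickly. We also rescale much less along the flow than across it, which is what makes the perturbation small in $C^{1,\alpha}$. The two-form is then deformed to a product near each stratum of the divisor. This step is in the spirit of the regularisation of symplectic normal crossing divisors in \cite{TMZ}, but we need uniform estimates and prescribed normal coordinates, and we give a direct proof.

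\medskip
\paragraph{\textbf{Summary of the paper.}}
Section \ref{sec:prelim} fixes terminology and quotes the local transversality theorem on which the construction rests. In section \ref{sec:hopf} we define Hopf maps and show that they turn the flow into a suspension after a real oriented blow-up. Section \ref{sec:sections} constructs two families of approximately holomorphic sections. In section \ref{sec:normal} we prove a normal form near their zero sets and assemble a Hopf map for a deformed two-form. Section \ref{sec:density} realises this deformation by a nearby hypersurface, which proves the main theorem, and shows that the exponent is sharp. Section \ref{sec:energies} deals with whole ranges of energies.

\section{Definitions and preliminary results}\label{sec:prelim}

All objects are smooth. Unless stated otherwise, $Y$ is a closed connected manifold of dimension $2m+1$, with $m\geq1$. Hermitian products are linear in the first argument, and $\omega_{\std}$ is the standard symplectic form on $\C^d$.

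\subsection{Hamiltonian structures}

\begin{defn}
A \emph{Hamiltonian structure} on $Y$ is a closed two-form $\omega$ of constant rank $2m$, together with an orientation of the line field $\ker\omega$. A \emph{characteristic field} is a positive section of $\ker\omega$.
\end{defn}

A cooriented hypersurface in a symplectic manifold $(W,\Omega)$ inherits a Hamiltonian structure. If it is a regular level of a function $H$, the characteristic fields are the positive multiples of $X_H$, where $i_{X_H}\Omega=-dH$. Let $\lambda$ be a one-form on $Y$ which is positive on $\ker\omega$. By the coisotropic neighbourhood theorem \cite{Got}, a neighbourhood of $Y$ is symplectomorphic to a neighbourhood of $\{r=0\}$ in
\begin{equation}\label{eq:collar}
\bigl(Y\times\R,\ \omega+d(r\lambda)\bigr).
\end{equation}
The hypersurfaces $C^1$-close to $Y$ are the graphs $\{r=h\}$ of $C^1$-small functions $h$. Such a graph carries the Hamiltonian structure
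\[ \omega_h=\omega+d(h\lambda). \]
If $h\to0$ in $C^{1,\alpha}$, then the characteristic field of $\omega_h$ normalised by $\lambda$ converges to that of $\omega$ in $C^\alpha$.

\begin{defn}(See \cite{MvK}.)
A \emph{global hypersurface of section} for a nowhere vanishing vector field on $Y$ is a compact embedded cooriented hypersurface $P$ such that $\partial P$ is invariant (possibly empty), the field is positively transverse to $P\setminus\partial P$, and every orbit outside $\partial P$ meets $P\setminus\partial P$ at some positive and at some negative time.
\end{defn}

This notion does not depend on the choice of characteristic field.

\subsection{Estimated transversality}

For a linear map $A$ between Euclidean spaces, put $\sm(A)=\min_{|b|=1}|A^*b|$. This number is positive exactly when $A$ is onto, and $|\sm(A)-\sm(A')|\leq|A-A'|$. Let $B\subset B^+\subset\C^m$ be the balls of radius $1$ and $11/10$. We use Donaldson's effective Sard theorem in the following form, due to Auroux.

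\begin{thm}\label{thm:local}\textbf{(Proposition 4 in \cite{Aur2} for $d\leq m$, Proposition 2 in \cite{Aur1} for $d=m+1$)}
There is an integer $p=p(m)>0$ with the following property. Let $1\leq d\leq m+1$ and $0<\delta<1/4$, and write $Q(\delta)=\log(1/\delta)^{-p}$. Let $F_\tau:B^+\to\C^d$, $\tau\in[-1,1]$, be a continuous family of maps with
\[ |F_\tau|\leq1,\qquad \|\bar\partial F_\tau\|_{C^1}\leq\delta Q(\delta). \]
Then there is a continuous family of complex affine maps $w_\tau:\C^m\to\C^d$, whose vectors of coefficients have norm at most $\delta$, such that
\[ \max\bigl(|F_\tau-w_\tau|,\ \sm(d(F_\tau-w_\tau))\bigr)\geq\delta Q(\delta)\quad\text{on }B,\text{ for all }\tau. \]
\end{thm}

\section{Hopf maps and the real oriented blow-up}\label{sec:hopf}

\begin{defn}
A \emph{Hopf map} for a Hamiltonian structure is a smooth map $f:Y\to S^{2N-1}\subset\C^N$, for some $N$, such that $df(X)=if$ for some characteristic field $X$.
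\end{defn}

Replacing $f$ by $\bar f$ shows that the existence of a Hopf map does not depend on the orientation of $\ker\omega$.

\begin{prop}\label{prop:section}\textbf{(Sections from Hopf maps)}
Let $f$ be a Hopf map for $\omega$, with characteristic field $X$ and flow $\varphi_t$.
\begin{enumerate}[label=(\roman*)]
\item There is a function $z:Y\to\C$ which has $0$ as a regular value and satisfies $dz(X)=iz$. Its zero set $D$ is invariant, and is empty or a closed submanifold of codimension two.
\item Each $P_\theta=z^{-1}(\R_{\geq0}\,e^{i\theta})$ is a global hypersurface of section with boundary $D$. Its return map is the restriction of $\varphi_{2\pi}$. It is a diffeomorphism of the compact manifold $P_\theta$, and a symplectomorphism of its interior.
\item The flow lifts to the real oriented blow-up $[Y;D]$, and there it is the suspension of this return map.
\item The one-form $\lambda_f=\im\langle df,f\rangle$ satisfies $\lambda_f(X)=1$ and $i_Xd\lambda_f=0$.
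\end{enumerate}
\end{prop}

\begin{proof}
(i) The map $Y\times\C^N\to\C$, $(y,c)\mapsto\sum c_jf_j(y)$, is a submersion, because $f$ has no zeros. By Sard's theorem, $0$ is a regular value of $z=\sum c_jf_j$ for almost every $c$. We have $z\circ\varphi_t=e^{it}z$, so $D$ is invariant.

(ii) Near $D$ the function $z$ is a submersion, and away from $D$ we have $d(\arg z)(X)=1$. So $P_\theta$ is a compact hypersurface with boundary $D$, and its interior is transverse to $X$. In particular $\omega$ is symplectic there. Every orbit outside $D$ meets $P_\theta$ at intervals of exactly $2\pi$, and the flow preserves $\omega$.

(iii) The blow-up is
\[ [Y;D]=\{(y,\theta)\in Y\times\R/2\pi\Z \mid y\in P_\theta\}. \]
The lifted flow is $(y,\theta)\mapsto(\varphi_t(y),\theta+t)$. It identifies $[Y;D]$ with the mapping torus of $\varphi_{2\pi}|_{P_0}$.

(iv) We have $\lambda_f(X)=|f|^2=1$. Since $f\circ\varphi_t=e^{it}f$, the flow preserves $\lambda_f$, and Cartan's formula gives $i_Xd\lambda_f=0$.
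\end{proof}

The hypersurfaces $P_\theta$ are thus the pages of an open book with binding $D$. Part (iv) says that $(\omega,\lambda_f)$ is a stable Hamiltonian structure \cite{CV}. We will use this to pass from one energy to nearby ones.

\section{Two families of approximately holomorphic sections}\label{sec:sections}

Fix a Hamiltonian structure $\omega$, a one-form $\lambda$ positive on $\ker\omega$, and an $\omega$-compatible complex structure $J$ on $\xi=\ker\lambda$. Fix also a number $0<a\leq1/4$.

\subsection{Anisotropic rescaling}

For a large integer $k$, set
\[ \varpi=k\omega,\qquad \ell=k^a\lambda,\qquad \kappa=k^{1/4}. \]
Let $g_k$ be the metric which makes $\xi$ and $\ker\omega$ orthogonal, and equals $\varpi(\cdot,J\cdot)$ on the first and $\ell^2$ on the second. Unit length is thus about $k^{-1/2}$ across the flow, and $k^{-a}$ along it.

From now on objects depend on $k$, and norms and distances refer to $g_k$. A tensor is \emph{bounded} if it and each of its covariant derivatives are bounded independently of $k$. It is $O(\epsilon_k)$ if its product with $\epsilon_k^{-1}$ is bounded. The same words apply to sections of a Hermitian line bundle with a unitary connection. \emph{Constants never depend on $k$.} They may depend on choices made earlier, and $k$ is always taken large at the end.

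Around each $y\in Y$ there is a flow box with coordinates $(x,\tau)\in\C^m\times\R$, centred at $y$, in which
\[ \omega=\omega_{\std}(x),\qquad \lambda(\partial_\tau)=1,\qquad (\xi_y,J_y)=(\C^m\times 0,\,i). \]
These charts can be obtained from finitely many flow boxes by a bounded set of affine changes of coordinates. Hence they have uniform size, and $\lambda$ and $J$ satisfy uniform $C^\infty$-bounds in them. Multiply $x$ by $k^{1/2}$ and $\tau$ by $k^a$, and keep the names of the coordinates. Write $\rho=|(x,\tau)|$ and $\rho_k=k^{a/4}$. On $\{\rho\leq4\rho_k\}$ we then have
\begin{equation}\label{eq:model}
\begin{gathered}
\varpi=\omega_{\std}(x),\qquad J=i+O\bigl(k^{-a}(1+\rho)\bigr),\\
\ell=d\tau+O\bigl(k^{-1/2}(1+\rho)\bigr),\qquad d\ell=O(k^{-1/2}),
\end{gathered}
\end{equation}
with the same bounds for all derivatives of the error terms. Here $\xi$ is identified with $\C^m$ by $dx$. For the second line, note that the coefficients of $\ell-d\tau$ have the form $k^{a-1/2}\,b(k^{-1/2}x,k^{-a}\tau)$ with $b(0)=0$.

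In particular $g_k$ is close to the Euclidean metric on these balls, with all derivatives. It follows that a $\frac12$-separated subset of $Y$ has at most $C(1+\rho)^{2m+1}$ points in any ball of radius $\rho\leq3\rho_k$.

\begin{rmk}\label{rmk:uniform}
The data $(\omega,\lambda,J)$ enter the constants below only through their $C^\infty$-bounds and those of the charts. All constants, and the lower bounds required of $k$, can therefore be chosen uniformly in a compact smooth family of such data.
\end{rmk}

\subsection{One line bundle with two connections}

Choose an integral class at bounded distance from $k[\omega]/2\pi$ in $H^2(Y;\R)$. Using harmonic forms for a fixed metric, we obtain a Hermitian line bundle $L$ with a unitary connection $\nabla^-$ of curvature $-i(\varpi+\beta_k)$, where the forms $\beta_k$ stay in a bounded subset of a finite-dimensional space. After rescaling, $\beta_k=O(k^{-1/2})$. Define a second unitary connection by
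\begin{equation}\label{eq:shift}
\nabla^+=\nabla^--i\kappa\ell.
\end{equation}
The two connections agree on $\xi$ and differ by the large amount $\kappa$ along the flow. By \eqref{eq:model}, both have curvature $-i\varpi+O(k^{-1/4})$.

Let $\bar\partial s$ be the $J$-antilinear part of $\nabla^\pm s|_\xi$. We call $s$ \emph{approximately holomorphic} for $\nabla^\pm$ if, with respect to this connection, $s$ is bounded and $\bar\partial s=O(k^{-a})$.

In the radial gauge on the rescaled chart at $y$,
\[ \nabla^\pm=d+\tfrac14\sum(x_j\,d\bar x_j-\bar x_j\,dx_j)+O\bigl(k^{-1/4}(1+\rho)\bigr). \]
Let $e_y^\pm$ be the section given in this gauge by $e^{-\rho^2/4}$, cut off between $\rho=\rho_k/2$ and $\rho=\rho_k$. The functions $e^{-\rho^2/4}$ and $x_je^{-\rho^2/4}$ are holomorphic in $x$ for the model connection. So \eqref{eq:model} shows that each of the sections $e=e_y^\pm$ and $e=x_je_y^\pm$ satisfies
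\begin{equation}\label{eq:peak}
|(\nabla^\pm)^le|\leq C_l\exp\bigl(-\operatorname{dist}(y,\cdot)^2/5\bigr),\qquad
|(\nabla^\pm)^l\bar\partial e|\leq C_l\,k^{-a}\exp\bigl(-\operatorname{dist}(y,\cdot)^2/5\bigr)
\end{equation}
for all $l\geq0$.

\subsection{Sections with normal crossings}

Let $\cJ=\cJ_+\sqcup\cJ_-$, where $\cJ_+$ and $\cJ_-$ are ordered sets with $m+1$ elements each. We consider sections $s_j$ of $L$ for $j\in\cJ$, and write $\nabla s_j$ for $\nabla^\pm s_j$ when $j\in\cJ_\pm$. For $I\subset\cJ$ put $s_I=(s_j)_{j\in I}$ and
\[ T_I=\max\bigl(|s_I|,\ \sm(\nabla s_I|_\xi)\bigr). \]

\begin{prop}\label{prop:sections}
There are approximately holomorphic sections $s_j$, $j\in\cJ$, and a constant $\eta>0$ such that for large $k$ we have $T_I\geq\eta$ on $Y$ whenever $1\leq|I|\leq m+1$.
\end{prop}

\begin{proof}
This is Donaldson's globalisation argument \cite{Don}. We include it because the scaling is not the usual one. Call $|s|+|\nabla s|_\xi|$ the \emph{size} of $s$ at a point. A perturbation of $s_I$ changes $T_I$ by at most its size.

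It suffices to show the following. Given approximately holomorphic sections with $|s_j|\leq1$, one set $I$ and $0<\epsilon<1$, there is an approximately holomorphic perturbation of $s_I$ of size at most $\epsilon$ after which $T_I$ has a positive lower bound independent of $k$. Indeed, we can then start from $s_j=0$ and treat the finitely many sets $I$ in turn, with values of $\epsilon$ that sum to less than $1$ and are small compared with the bounds already achieved.

\emph{Local step.} Suppose that the sections are approximately holomorphic with $|s_j|\leq2$, and let $0<\delta<1/4$. In the rescaled chart at $y$, define $F:B^+\times[-1,1]\to\C^I$ by $s_j=C_0F_je_y^\pm$. A constant $C_0$ depending only on $m$ ensures $|F|\leq1$. The map $F$ is bounded, and by \eqref{eq:model} its antiholomorphic derivative in $x$ is $O(k^{-a})$. So for large $k$, Theorem \ref{thm:local} provides affine maps $w_\tau$.

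As $k$ and $y$ vary, the maps $F$ form a $C^1$-precompact set. Cover this set by finitely many small $C^1$-balls centred in it, and smooth the family $w_\tau$ belonging to each centre. At the price of halving the lower bound in Theorem \ref{thm:local}, we may thus take $w_\tau$ from a finite list of smooth families, independent of $k$ and $y$. We extend these to all $\tau\in\R$, with coefficients of norm at most $\delta$ that are constant for large $|\tau|$.

Now subtract $C_0\,w_{\tau,j}(x)\,e_y^\pm$ from $s_j$ for each $j\in I$. This perturbation satisfies estimates of the form \eqref{eq:peak}. Because $d\tau|_\xi=O(k^{-1/2}(1+\rho))$, the $\tau$-derivative of $w_\tau$ contributes a negligible amount to its size when $k$ is large. Hence there are constants $C_1,c_1>0$, \emph{independent of $\delta$ and of the sections}, such that for large $k$:
\begin{itemize}
\item the perturbation has size at most $C_1\delta\exp(-\operatorname{dist}(y,\cdot)^2/5)$;
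\item after the perturbation, $T_I\geq c_1\delta Q(\delta)$ on the ball of radius $\frac12$ around $y$.
\end{itemize}

\emph{Global step.} Take a maximal $\frac12$-separated subset of $Y$. The balls of radius $\frac12$ around its points cover $Y$. Given a large constant $\Delta$, divide it into $M\leq C\Delta^{2m+1}$ classes, each of them $\Delta$-separated. For $n=1,\dots,M$ in turn, apply the local step simultaneously at all points of the $n$-th class, with parameter $\delta_n$, where
\[ \delta_{n+1}=c_2\,\delta_nQ(\delta_n),\qquad 0<c_2\leq\tfrac12. \]
By the Gaussian decay and the bound on the number of points in a ball, the sum of the perturbations at stage $n$ is approximately holomorphic and has size at most $C_2\delta_n$. Here $C_2$ is independent of $n$ and $\Delta$. Choose $\delta_1$ with $2C_2\delta_1\leq\epsilon$. Then the total size is at most $\epsilon$, and $|s_j|\leq2$ throughout.

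Consider the ball of radius $\frac12$ around a point of the $n$-th class. After increasing $C_2$ at the outset, the other points of that class contribute a size of at most $C_2\delta_ne^{-\Delta^2/10}$ there. The later stages contribute at most $2C_2\delta_{n+1}$. If we choose $c_2\leq c_1/(8C_2)$, the final sections satisfy $T_I\geq\frac12c_1\delta_nQ(\delta_n)$ on this ball, provided that
\begin{equation}\label{eq:Delta}
C_2\,e^{-\Delta^2/10}\leq\tfrac14c_1Q(\delta_n)\qquad(1\leq n\leq M).
\end{equation}
The numbers $x_n=\log(1/\delta_n)$ satisfy $x_{n+1}=x_n+p\log x_n+\log(1/c_2)$, so $x_n\leq Cn^2$. Thus the right side of \eqref{eq:Delta} is bounded below by a constant times a negative power of $\Delta$, and \eqref{eq:Delta} holds for large $\Delta$. The number of stages does not depend on $k$, so the proof is complete.
\end{proof}

We fix these sections. If $|I|=m+1$, then $\nabla s_I|_\xi$ cannot be onto, so $|s_I|\geq\eta$. Therefore
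\begin{equation}\label{eq:few}
\text{at each point, at most $m$ of the $s_j$ have modulus less than }\eta/\sqrt{m+1}.
\end{equation}

\section{A normal form near the divisor}\label{sec:normal}

The zero sets of the $s_j$ form a divisor with normal crossings, which is not yet invariant. In this section we deform $\varpi$ so that suitable normal coordinates to all its strata become first integrals.

\subsection{Split forms}

Let $I\subset\cJ$ with $|I|\leq m$. Let $i_\pm(I)$ be the least element of $\cJ_\pm\setminus I$, and put
\[ Y_I=\{y\in Y\mid s_i(y)\neq0\text{ for all }i\notin I\}. \]
Write $\hat s=s/|s|$. We define $u^I:Y_I\to\C^I$ and a two-form $\omega_I$ on $Y_I$ by
\[ u^I_j=\langle s_j,\hat s_{i_\pm(I)}\rangle\quad(j\in I\cap\cJ_\pm),\qquad\qquad \omega_I=(u^I)^*\omega_{\std}. \]
Thus $|u^I_j|=|s_j|$. The two sections in this product are bounded for the \emph{same} connection. Hence $u^I$ is bounded on any set where the $|s_i|$ with $i\notin I$ have a positive lower bound. On such a set,
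\begin{equation}\label{eq:du}
\bigl|du^I_j-\langle\nabla s_j,\hat s_{i_\pm(I)}\rangle\bigr|\leq C|s_j|.
\end{equation}

\begin{defn}
A two-form $\varpi'$ is \emph{$I$-split} at $y\in Y_I$ if $\varpi'-\omega_I$ has rank at most $2(m-|I|)$ in a neighbourhood of $y$.
\end{defn}

\begin{lem}\label{lem:split}
Let $I\subset K\subset\cJ$ with $|K|\leq m$, and let $\varpi'$ be $K$-split at $y\in Y_K$.
\begin{enumerate}[label=(\roman*)]
\item If $y\in Y_I$, then $\varpi'$ is $I$-split at $y$.
\item If $\varpi'$ has rank $2m$, then $du^K$ vanishes on $\ker\varpi'$ near $y$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By continuity we may work on the dense set where no section vanishes. With $\mu_j=|s_j|^2/2$ and $\psi^I_j=\arg u^I_j$, we have $\omega_I=\sum_{j\in I}d\mu_j\wedge d\psi^I_j$. Let $j\in I\cap\cJ_\pm$ and $l=i_\pm(I)$. If $l\notin K$, then $l=i_\pm(K)$ and $\psi_j^K=\psi_j^I$. If $l\in K$, then $\psi^K_j-\psi^I_j=\psi^K_l$. It follows that
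\[ \omega_K-\omega_I=\sum_{l\in K\setminus I}d\tilde\mu_l\wedge d\psi^K_l, \]
where $\tilde\mu_l=\mu_l+\sum_{j\in I\cap\cJ_\pm}\mu_j$ if $l=i_\pm(I)$, and $\tilde\mu_l=\mu_l$ otherwise. This form has rank at most $2(|K|-|I|)$, which proves (i).

(ii) View two-forms as maps $TY\to T^*Y$. The image of $\varpi'$ has dimension $2m$. It is contained in the sum of the image of $\varpi'-\omega_K$ and the span of the real and imaginary parts of $du^K$. This sum has dimension at most $2m$, so it equals the image of $\varpi'$, which annihilates $\ker\varpi'$.
\end{proof}

\subsection{Admissible forms}

Let $\Theta$ be a symplectic form on a vector space $V$. Its inverse $\pi$ is the bivector with $\pi(i_v\Theta,i_w\Theta)=\Theta(v,w)$. We call a real linear map $U$ from $V$ to a Hermitian space \emph{$c$-positive} for $\Theta$, where $c>0$, if
\[ \pi(\re\zeta,\im\zeta)\geq c|b|^2\qquad\text{for all }b,\text{ where }\zeta=\langle U(\cdot),b\rangle. \]
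It is \emph{positive} if this holds for some $c>0$.

\begin{lem}\label{lem:linear}
A map $U:V\to\C^d$ is positive if and only if it is onto, $\ker U$ is symplectic, and the restriction of $\Theta$ to the symplectic complement $N$ of $\ker U$ tames the complex structure induced by $U:N\cong\C^d$.
\end{lem}

\begin{proof}
If $U$ is positive, then $b\mapsto\re\zeta$ is injective and $\pi$ is non-degenerate on the annihilator of $\ker U$. So $U$ is onto and $\ker U$ is symplectic. Assume these two properties, and define $v$ by $i_v\Theta=\re\zeta$. Then $b\mapsto v$ is an isomorphism $\C^d\to N$ of real vector spaces, and
\[ \pi(\re\zeta,\im\zeta)=-\im\zeta(v)=\re\zeta(iv)=\Theta(v,iv). \qedhere \]
\end{proof}

The lemma holds with uniform bounds in both directions, because the pairs $(\Theta,U)$ with given bounds on $\Theta$, $\pi$, $U$ and $1/c$ form a compact set.

\begin{defn}
A closed two-form $\varpi'$ on $Y$, depending on $k$, is \emph{admissible} if it is bounded, $\varpi'|_\xi$ is non-degenerate with bounded inverse, and there is a constant $c>0$ such that $\nabla s_I|_\xi$ is $c$-positive for $\varpi'|_\xi$ at every zero of $s_I$, for every $I$.
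\end{defn}

The form $\varpi$ is admissible. Indeed, at a zero of $s_I$ the form $\zeta=\langle\nabla s_I|_\xi,b\rangle$ satisfies $|\re\zeta|\geq\eta|b|$, and it is $J$-linear up to an error of norm at most $Ck^{-a}|b|$. For a $J$-linear form one has $\pi(\re\zeta,\im\zeta)=|\re\zeta|^2$.

\begin{thm}\label{thm:normal}\textbf{(Normal form near the divisor)}
There are a constant $0<\delta<\eta/\sqrt{m+1}$ and a piecewise linear path of one-forms $\nu_t$, $t\in[0,1]$, with $\nu_0=0$ and $\dot\nu_t$ bounded, such that:
\begin{enumerate}[label=(\roman*)]
\item the forms $\varpi_t=\varpi+d\nu_t$ are admissible, uniformly in $t$;
\item for every $K$ with $|K|\leq m$, the form $\varpi_1$ is $K$-split at each point of $Y_K$ where $|s_j|<\delta$ for all $j\in K$.
\end{enumerate}
\end{thm}

\begin{proof}
Say that a form has property $(S_d)$ if, for some constant $0<\delta<\eta/\sqrt{m+1}$, it satisfies (ii) for all $K$ with $d\leq|K|\leq m$. Property $(S_{m+1})$ is empty, and (ii) is automatic for $K=\emptyset$. So it suffices to prove the following for $1\leq d\leq m$: if $\varpi'$ is admissible and has $(S_{d+1})$, then there is a bounded one-form $\nu$ such that the forms $\varpi'+t\,d\nu$, $t\in[0,1]$, are uniformly admissible and $\varpi'+d\nu$ has $(S_d)$.

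Let $\delta$ be the constant in $(S_{d+1})$. By \eqref{eq:few} and Lemma \ref{lem:split}(i), applied with $K=\{j\mid|s_j(y)|<\delta\}$, we have for every $I$:
\begin{equation}\label{eq:inherit}
\begin{gathered}
\text{$\varpi'$ is $I$-split at $y\in Y_I$ if $|s_j(y)|<\delta$ holds}\\
\text{for all $j\in I$, and for at least $d+1$ indices in total.}
\end{gathered}
\end{equation}
Fix $I$ with $|I|=d$, and write $u=u^I$. For $b>0$ put
\[ V_I(b)=\{|u|<\varrho,\ \ |s_i|>b\delta\text{ for all }i\notin I\}. \]
The constant $\varrho<\delta/2$ will be decreased finitely many times.

\emph{Step 1: a retraction onto the stratum.} For small $\varrho$, Proposition \ref{prop:sections} and \eqref{eq:du} give a bounded right inverse of $du|_\xi$ on $V_I(1/16)$. Use it to lift the segment from $u(y)$ to $0$. As the $|s_i|$ are uniformly Lipschitz, this joins each $y\in V_I(1/8)$ to a zero of $u$ by a path in $V_I(1/16)$ of length at most $C\varrho$. At the zeros of $u$, the map $du|_\xi$ is uniformly positive for $\varpi'|_\xi$, by admissibility and \eqref{eq:du}. All data are bounded, so for small $\varrho$ it is uniformly positive on all of $V_I(1/8)$.

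On this set, Lemma \ref{lem:linear} gives a $\varpi'$-orthogonal splitting
\[ \xi=\xi_0\oplus N,\qquad \xi_0=\xi\cap\ker du, \]
and a bounded inverse $A:\C^I\to N$ of $du|_N$. For $y\in V_I(1/4)$ and $t\in[0,1]$, define $p_t(y)$ by the differential equation
\[ \dot p_t(y)=A_{p_t(y)}\bigl(u(y)\bigr),\qquad p_1(y)=y. \]
For small $\varrho$ the solution stays in $V_I(1/8)$. We have $u\circ p_t=tu$ and $|\dot p_t|\leq C|u|$, and all derivatives of the maps $p_t$ are uniformly bounded in the rescaled charts. The map $p_0$ takes values in the submanifold $\{u=0\}$, which has dimension $2(m-d)+1$. Hence
\[ \varpi''=p_0^*\varpi'+\omega_I \]
is $I$-split on $V_I(1/4)$. By the homotopy formula, $\varpi''=\varpi'+d\nu_I$, where
\begin{equation}\label{eq:nu}
\nu_I=\tfrac12\,\omega_{\std}\bigl(u,du(\cdot)\bigr)-\int_0^1\varpi'\bigl(\dot p_t,dp_t(\cdot)\bigr)\,dt.
\end{equation}
This one-form is bounded, and $|\nu_I|\leq C|u|$.

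\emph{Step 2: nothing changes near the deeper strata.} We claim that $\nu_I$ vanishes at each $y\in V_I(1/4)$ where $|s_i|<3\delta/4$ for some $i\notin I$. For small $\varrho$ we have $|s_i|<\delta$ along the path $p_t(y)$. By \eqref{eq:inherit}, the form $\sigma=\varpi'-\omega_I$ has rank at most $2(m-d)$ along this path, so $\xi\cap\ker\sigma$ has dimension at least $2d$. For $v\in\xi\cap\ker\sigma$ and $w\in\xi_0$, we get $\varpi'(v,w)=\omega_I(v,w)=0$. Thus $\xi\cap\ker\sigma$ is contained in $N$, and equals $N$ for dimension reasons. Since $\dot p_t\in N$, we may replace $\varpi'$ by $\omega_I$ in \eqref{eq:nu}. The integrand becomes $\omega_{\std}(u,t\,du(\cdot))$, and the claim follows.

\emph{Step 3: interpolation.} At a zero of $u$ we have $dp_0=\operatorname{id}-A\circ du$. On $\xi$ this is the projection to $\xi_0$ along $N$. So at such a point
\[ \bigl((1-t)\varpi'+t\varpi''\bigr)\big|_\xi=\varpi'|_{\xi_0}\oplus\bigl((1-t)\varpi'|_N+t\,\omega_{\std}\bigr),\qquad t\in[0,1], \]
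where $N$ is identified with $\C^I$ by $du$. Both forms on $N$ tame $i$, and taming is a convex condition. By Lemma \ref{lem:linear}, the left side has a uniformly bounded inverse and $du|_\xi$ is uniformly positive for it. Each point of $V_I(1/2)$ is joined to a zero of $u$ by a path in $V_I(1/4)$ of length at most $C\varrho$. After decreasing $\varrho$ once more, the same two properties therefore hold on all of $V_I(1/2)$. We now fix $\varrho$, with the same value for all $I$.

\emph{Step 4: cutting off.} Given $\epsilon>0$, choose $\chi:[0,\infty)\to[0,1]$ which equals $1$ near $0$, vanishes on $[\varrho/2,\infty)$, and satisfies $|\rho\chi'(\rho)|\leq\epsilon$. This is possible because $\int_0^1d\rho/\rho$ diverges. By Step 2, the form $\chi(|u|)\nu_I$ has compact support in $V_I(1/2)$, and we extend it by zero. The sets $V_I(1/2)$ with $|I|=d$ are pairwise disjoint, since $\varrho<\delta/2$. Put
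\[ \nu=\sum_{|I|=d}\chi(|u^I|)\,\nu_I. \]
This form is bounded. On $V_I(1/2)$,
\[ \varpi'+t\,d\nu=(1-t\chi)\varpi'+t\chi\,\varpi''+t\,d\chi\wedge\nu_I. \]
Since $|\nu_I|\leq C|u|$, the last term has pointwise norm at most $C\epsilon$, with $C$ independent of $\epsilon$. For small $\epsilon$, Step 3 shows that $(\varpi'+t\,d\nu)|_\xi$ has a bounded inverse and that $du|_\xi$ is uniformly positive for it. Only sections with index in $I$ can vanish in $V_I(1/2)$. So by \eqref{eq:du}, the forms $\varpi'+t\,d\nu$ are uniformly admissible.

It remains to check $(S_d)$. Choose $\delta'>0$ with $\sqrt d\,\delta'<\varrho$, so small that $\chi=1$ on $[0,\sqrt d\,\delta']$. Let $|K|\geq d$, and let $y\in Y_K$ satisfy $|s_j(y)|<\delta'$ for all $j\in K$. Suppose first that $y\in V_I(1/2)$ for some $I$ with $|I|=d$. Then $K\subset I$, so $K=I$, and near $y$ the form $\varpi'+d\nu$ equals the $K$-split form $\varpi''$. In the remaining case $\nu$ vanishes near $y$, and at least $d+1$ sections have modulus less than $\delta$ at $y$. Then \eqref{eq:inherit} applies.
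\end{proof}

\subsection{Construction of a Hopf map}

Since $\varpi_1$ is admissible, it is a Hamiltonian structure. Its kernel is spanned by a bounded vector field $X'$ with $\ell(X')=1$.

\begin{prop}\label{prop:hopf}
For large $k$, the form $\varpi_1$ has a Hopf map $f$ with $\lambda_f=\kappa\ell+O(1)$.
\end{prop}

\begin{proof}
Let $\delta$ be as in Theorem \ref{thm:normal}. Choose smooth functions $\chi_0$ and $g$ on $[0,\infty)$ as follows: $\chi_0=1$ on $[0,\delta/4]$ and $\chi_0=0$ on $[\delta/2,\infty)$, while $g$ is positive, constant near $0$, and $g(\rho)=1/\rho$ for $\rho\geq\delta/2$. For $j\in\cJ_\pm$ put
\[ \tilde s_j=g(|s_j|)\prod_{i\in\cJ_\pm,\ i<j}\chi_0(|s_i|)\ s_j, \]
and define
\[ F=\bigl(\langle\tilde s_i,\tilde s_j\rangle\bigr)_{i\in\cJ_+,\,j\in\cJ_-}:Y\to\C^{(m+1)^2}. \]
By \eqref{eq:few}, at every point each of $\cJ_+$ and $\cJ_-$ contains a first index $j$ with $|s_j|>\delta/4$. For this index, $|\tilde s_j|=|s_j|\,g(|s_j|)$. So $|F|$ has a positive lower bound independent of $k$, and we set $f=F/|F|$.

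Fix $y\in Y$, and let $K=\{j\mid|s_j(y)|<\delta\}$ and $i_\pm=i_\pm(K)$. Near $y$ we have $|s_{i_\pm}|>\delta/2$. Therefore $\tilde s_j=0$ for $j>i_\pm$ in $\cJ_\pm$, and $g(|s_{i_\pm}|)s_{i_\pm}=\hat s_{i_\pm}$. The indices $j<i_\pm$ lie in $K$, and for them $s_j=u^K_j\,\hat s_{i_\pm}$. So every $\tilde s_j$ with $j\in\cJ_\pm$ is a function of $u^K$ times $\hat s_{i_\pm}$. Near $y$ we obtain
\[ f=q\cdot\Gamma(u^K),\qquad q=\langle\hat s_{i_+},\hat s_{i_-}\rangle\in S^1, \]
where the sphere-valued map $\Gamma$ does not depend on $k$.

By Theorem \ref{thm:normal} and Lemma \ref{lem:split}(ii), we have $du^K(X')=0$ near $y$. It follows that
\[ df(X')=i\,\lambda_f(X')\,f, \]
and this identity holds on all of $Y$. Moreover, $\lambda_f-d\arg q$ is bounded, because $u^K$ is. Finally, \eqref{eq:shift} gives
\[ \frac{dq}{q}=i\kappa\ell+\langle\nabla^+\hat s_{i_+},\hat s_{i_+}\rangle+\langle\hat s_{i_-},\nabla^-\hat s_{i_-}\rangle=i\kappa\ell+O(1). \]
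Thus $\lambda_f=\kappa\ell+O(1)$. In particular $\lambda_f(X')=\kappa+O(1)$ is positive for large $k$, and $f$ is a Hopf map with characteristic field $X'/\lambda_f(X')$.
\end{proof}

\section{Density of energy levels with a hypersurface of section}\label{sec:density}

\begin{thm}\label{thm:main}\textbf{(Density of global hypersurfaces of section)}
Let $\omega$ be a Hamiltonian structure on a closed manifold $Y$ of dimension at least three, let $\lambda$ be positive on $\ker\omega$, and let $0<\alpha<1$. There are smooth functions $h_k$, converging to $0$ in $C^{1,\alpha}$, such that each $\omega+d(h_k\lambda)$ has a Hopf map.

Consequently, every closed cooriented hypersurface in a symplectic manifold of dimension at least four is a $C^{1,\alpha}$-limit of smooth hypersurfaces whose characteristic flows have a global hypersurface of section, with all the properties in Proposition \ref{prop:section}.
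\end{thm}

For the proof we have to realise $\varpi_1$ on a graph. In the collar \eqref{eq:collar}, use the coordinate $\hat r=k^{1-a}r$. Then $k$ times the symplectic form is
\[ \Omega_0=\varpi+d(\hat r\ell). \]
Boundedness on $Y\times\R$ refers to the metric $g_k+d\hat r^2$.

\begin{lem}\label{lem:moser}
There is a constant $C_*$ with the following property. For every $R>C_*$ and all sufficiently large $k$, there is a function $G$ on $Y\times[-R,R]$ such that:
\begin{enumerate}[label=(\roman*)]
\item $G-\hat r$ is bounded, $|G-\hat r|<C_*$, and $\partial G/\partial\hat r=1+O(\kappa^{-1})$;
\item for $|c|\leq R-C_*$, the level $\{G=c\}$ is the graph of a bounded function on $Y$, and the Hamiltonian structure induced on it by $\Omega_0$ has a Hopf map.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\lambda'=\lambda_f/\kappa$. By Propositions \ref{prop:hopf} and \ref{prop:section}(iv), we have $\lambda'=\ell+O(\kappa^{-1})$ and $i_{X'}d\lambda'=0$. Consider the path
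\[ \Omega_t=\begin{cases}
\varpi_t+d(\hat r\ell), & 0\leq t\leq1,\\
\varpi_1+d(\hat r\ell)+(t-1)\,d\bigl(\hat r(\lambda'-\ell)\bigr), & 1\leq t\leq2.
\end{cases} \]
On any fixed range of $\hat r$,
\[ \Omega_t=\varpi_{\min(t,1)}+d\hat r\wedge\ell+O(\kappa^{-1}). \]
The leading term is invariant under translations in $\hat r$. It is non-degenerate with bounded inverse, because $\varpi_t|_\xi$ is. So $\Omega_t$ is symplectic on that range for large $k$.

We apply Moser's argument. Define $Z_t$ by $i_{Z_t}\Omega_t=-\dot\nu_t$ for $t<1$, and by $i_{Z_t}\Omega_t=-\hat r(\lambda'-\ell)$ for $t>1$. Then $Z_t=Z^0_t+O(\kappa^{-1})$, where
\[ i_{Z^0_t}(\varpi_t+d\hat r\wedge\ell)=-\dot\nu_t\quad(t<1),\qquad\qquad Z^0_t=0\quad(t>1). \]
The field $Z^0_t$ is bounded and invariant under translations in $\hat r$. Put $C_*=1+\sup|Z^0_t|$, with the supremum taken over all points, all $t$ and all large $k$. This constant does not depend on $R$.

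For large $k$, the flow $\Phi_t$ of $Z_t$ is defined on $Y\times[-R,R]$ up to time $2$. It moves points by less than $C_*$, and $\Phi_2^*\Omega_2=\Omega_0$. In the rescaled charts it differs by $O(\kappa^{-1})$ from the flow of $Z^0_t$, which commutes with translations in $\hat r$. Hence $G=\hat r\circ\Phi_2$ satisfies (i).

Let $|c|\leq R-C_*$. By (i) and the implicit function theorem, $\{G=c\}$ is the graph of a bounded function. The map $\Phi_2$ embeds this closed manifold in the connected manifold $Y\times\{c\}$ of the same dimension, so it is a diffeomorphism between them. The restriction of $\Omega_2$ to $Y\times\{c\}$ is $\varpi_1+c\,d\lambda'$. Its kernel is spanned by $X'$, so $f$ is a Hopf map for it. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $Y$ is connected. Choose the exponent $a$ with $a<(1-\alpha)/2$, and apply Lemma \ref{lem:moser} with $R=C_*+1$ and $c=0$. We obtain a graph $\{\hat r=\hat h_k\}$ with a Hopf map, where $\hat h_k$ is bounded. In the original coordinate it is the graph of $h_k=k^{a-1}\hat h_k$. Undoing the rescaling multiplies a derivative of order $l$ by at most $k^{l/2}$. For a fixed metric on $Y$ we therefore get
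\[ \|h_k\|_{C^1}\leq Ck^{a-1/2},\qquad \|h_k\|_{C^2}\leq Ck^{a}. \]
By interpolation, $\|h_k\|_{C^{1,\alpha}}\leq Ck^{a-(1-\alpha)/2}$, which tends to $0$. The second statement follows from \eqref{eq:collar} and Proposition \ref{prop:section}.
\end{proof}

\begin{cor}
Let $\lambda$ be a contact form on a closed manifold of dimension at least three, and let $0<\alpha<1$. Then $\lambda$ is a $C^{1,\alpha}$-limit of contact forms for the same contact structure whose Reeb flows have a global hypersurface of section.
\end{cor}

\begin{proof}
Take $\omega=d\lambda$. Then $\omega+d(h_k\lambda)=d((1+h_k)\lambda)$.
\end{proof}

Anosov flows are a known source of robust obstructions to stability \cite{CFP,CG}. A similar argument shows that the first statement of Theorem \ref{thm:main} is sharp.

\begin{prop}\label{prop:sharp}
Let $Y$ be the unit cotangent bundle of a closed connected negatively curved manifold of dimension $m+1\geq2$. No smooth hypersurface sufficiently $C^2$-close to $Y$ has a Hopf map.
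\end{prop}

\begin{proof}
Let $\lambda$ be the Liouville form on $Y$, and let $h$ be $C^2$-small. The characteristic field of $\omega_h$ normalised by $\lambda$ is $C^1$-close to the geodesic field, so it is Anosov. It preserves the volume form $\lambda\wedge\omega_h^m$, and therefore has a dense orbit \cite{Ano}. Suppose that $f$ is a Hopf map. The functions $|f_j|$ are constant along orbits, hence constant, and so some $f_j$ has no zeros. The closed form $d\arg f_j$ is then non-zero on $\ker\omega_h$, so $d\arg f_j\wedge\omega_h^m$ is a volume form. It is also exact, because $\omega_h$ is. This contradicts Stokes' theorem.
\end{proof}

\section{Hypersurfaces of section for most energies}\label{sec:energies}

The constant $C_*$ in Lemma \ref{lem:moser} does not depend on $R$. So the band of good hypersurfaces is much wider than the displacement needed to create it, and we can fill most of a range of energies with such bands.

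\begin{thm}\label{thm:energies}\textbf{(Sections on most energy levels)}
Let $(W,\Omega)$ be a closed symplectic manifold of dimension at least four, let $H\in C^\infty(W)$, and let $\epsilon>0$. There are $H'\in C^\infty(W)$ with $\|H'-H\|_{C^1}<\epsilon$ and a set $\mathcal E\subset\R$ of Lebesgue measure less than $\epsilon$ such that every non-empty level $\{H'=E\}$ with $E\notin\mathcal E$ is regular, and each of its components has a Hopf map and a global hypersurface of section.
\end{thm}

\begin{proof}
The set $H(W)$ is a finite union of compact intervals, and the critical values form a compact null set. So we can cover $H(W)$, up to measure $\epsilon/2$, by finitely many disjoint compact intervals $\Lambda\subset H(W)$ of regular values. We describe the perturbation over one such interval, treating the components of a level separately.

For $E\in\Lambda$ choose, smoothly in $E$, a one-form $\lambda$ on $\{H=E\}$ with $\lambda(X_H)=1$, a complex structure $J$, and a collar \eqref{eq:collar}. Then $dH=dr$ along $\{r=0\}$, so $H-E-r$ vanishes to second order there. By Remark \ref{rmk:uniform}, the constants in Lemma \ref{lem:moser} are uniform in $E$.

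Fix a small $\gamma>0$, then a large $R$ with $\gamma R>2$, and put $\epsilon_k=k^{a-1}$, so that $r=\epsilon_k\hat r$. Divide $\Lambda$, apart from a shorter remainder, into intervals of length $(2R+2)\epsilon_k$, with midpoints $E_n$. Let $W_n=\{|\hat r|\leq R\}$ be the band around $\{H=E_n\}$. For large $k$,
\begin{equation}\label{eq:bands}
\{|H-E_n|<(R-1)\epsilon_k\}\subset W_n\subset\{|H-E_n|<(R+1)\epsilon_k\},
\end{equation}
so the bands are disjoint. Let $G$ be the function of Lemma \ref{lem:moser} on $W_n$. Choose a cut-off function $\beta(\hat r)$ which equals $1$ for $|\hat r|\leq(1-\gamma)R$, vanishes near $\pm R$, and satisfies $|\beta'|\leq2/(\gamma R)$. Define $H'=H$ outside the bands, and on $W_n$ put
\[ H'=(1-\beta)H+\beta\,(E_n+\epsilon_kG)=H+\beta\,\epsilon_k(G-\hat r)-\beta\,(H-E_n-r). \]

We estimate $H'-H$ in a fixed metric on $W$. The last term tends to $0$ in $C^1$ as $k\to\infty$, since $H-E_n-r$ vanishes to second order. The term $\beta\,\epsilon_k(G-\hat r)$ and its first derivatives along the level are at most $Ck^{a-1/2}$. Its derivative in $r$ is
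\[ \beta'\,(G-\hat r)+\beta\,(\partial G/\partial\hat r-1), \]
which has modulus at most $2C_*/(\gamma R)+O(\kappa^{-1})$. Taking first $R$ and then $k$ large, we obtain
\[ \|H'-H\|_{C^1}<\epsilon,\qquad |H'-H|\leq(C_*+1)\epsilon_k,\qquad \partial H'/\partial r>0\ \text{ on each }W_n. \]

Let $|c|\leq(1-\gamma)R-C_*$. The graph $\{G=c\}$ lies in the region where $\beta=1$, so $H'=E_n+\epsilon_kc$ on it. There are no other points of this level in $W_n$, since $H'$ increases with $r$. There are none outside $W_n$ either, because there \eqref{eq:bands} gives
\[ |H'-E_n|\geq(R-C_*-2)\epsilon_k>|c|\,\epsilon_k. \]
So this level is regular, and it has a Hopf map by Lemma \ref{lem:moser}.

These energies fill the fraction $((1-\gamma)R-C_*)/(R+1)$ of each interval of the subdivision, which is as close to $1$ as we like. The remainders of the intervals $\Lambda$, and the set $H'(W)\setminus H(W)$, have measure tending to $0$ as $k\to\infty$. Hence the remaining values of $H'$ form a set of measure less than $\epsilon$.
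\end{proof}

\section{Conclusions and outlook}

We have shown that the reduction of a Hamiltonian flow to a symplectic return map is available for a dense set of closed energy levels, with any number of degrees of freedom and without any assumption on the cohomology class of the symplectic form. After a real oriented blow-up along a smooth invariant submanifold, each of these flows becomes a suspension.

These are approximation results. They do not assert that the original flow has a section, and Proposition \ref{prop:sharp} concerns Hopf maps only, so it does not decide whether sections are dense in finer topologies. The boundary $D$ is obtained from Sard's theorem, and we do not claim that the two-form has maximal rank on it.

Two questions remain. The first is whether the exceptional set in Theorem \ref{thm:energies} can be removed over a compact interval of regular values. Our transversality argument allows one real parameter, the time, and the energy would be a second one. The second question is how complicated the pages must be, in terms of the size of the perturbation and the dynamics of the original flow.

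\end{document}
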